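\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\cZ{\mathcal Z}
\newcommand\cC{\mathcal C}
\newcommand\id{\mathrm{id}}
\renewcommand{\d}{\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hess}{Hess}

\title{A stable $s$-cobordism theorem for Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a symplectomorphism between Weinstein manifolds of finite type, once multiplied
by any Weinstein manifold of positive dimension, is homotopic to a Weinstein deformation
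equivalence if and only if its Whitehead torsion vanishes. In general the two products differ
by a flexible Weinstein $h$-cobordism. Stably, Courte's construction is therefore the only way
to change the contact manifold at infinity without changing the symplectic form.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Besides its symplectic form, a Weinstein manifold of finite type has a contact manifold at
infinity and a handle decomposition. How much of this does the symplectic form determine?
K.~Cieliebak and Y.~Eliashberg raised the question for the contact manifold
\cite[p.~239]{CE}, and Eliashberg for the Weinstein homotopy class
\cite[Problems 1.4 and 1.5]{El}. S.~Courte \cite{Co1} found that something is lost. A flexible
Weinstein $h$-cobordism can change the diffeomorphism type of a contact manifold, yet it changes
neither its symplectization nor the completion of a filling. Whether anything besides Whitehead
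torsion is lost has remained open. A symplectomorphism only provides an invertible Liouville
cobordism, and it is not known whether such a cobordism must be flexible Weinstein
\cite[Remark 2.3]{Co2}.

We show that nothing else is lost after multiplication by a second Weinstein manifold, which can
be arbitrary. Throughout, Liouville and Weinstein manifolds are connected and of finite type.
A deformation equivalence involves a homotopy of structures on a \emph{compact} domain (see
section 3), so it induces a contactomorphism at infinity.

\begin{thm}\label{main}
Let $\psi : X \to X'$ be a symplectomorphism between Weinstein manifolds of dimension $\geq 4$,
with Whitehead torsion $\tau(\psi) \in \Wh(\pi_1 X)$. Let $P$ be a Weinstein manifold of
positive dimension.
\begin{enumerate}
\item Up to Weinstein deformation equivalence, $X' \times P$ is obtained from $X \times P$ by
attaching a flexible Weinstein $h$-cobordism with torsion $\chi(P)\tau(\psi)$.
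\item The map $\psi \times \id_P$ is homotopic to a Weinstein deformation equivalence if and
only if $\chi(P)\tau(\psi) = 0$.
\end{enumerate}
\end{thm}

Nothing is assumed about $\psi$ at infinity. Part (1) is a stable converse to Courte's theorem.
Part (2) implies that if $X$ and $X'$ are simply connected and symplectomorphic, then for every
$P$ of positive dimension the handle decompositions of $X \times P$ and $X' \times P$ are
related by a Weinstein homotopy, and their contact manifolds at infinity are contactomorphic.

For a subcritical factor such as $P = \C$, the theorem follows from the known $h$-principles,
but then the product forgets all the rigidity of $X$. The point is that $P$ can be $T^*S^2$, a
pair of pants, or Ramanujam's surface, which is contractible and has non-zero symplectic
cohomology \cite{SS}. By the K\"unneth formula \cite{Oa}, such factors do not kill the symplectic
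cohomology of $X$.

As an example, let $Q$ and $Q'$ be closed manifolds of dimension $\geq 2$ with symplectomorphic
cotangent bundles. M.~Abouzaid and T.~Kragh \cite{AK} proved that the torsion then vanishes.
Hence the unit cotangent bundles of $Q \times R$ and $Q' \times R$ are contactomorphic for every
closed manifold $R$ of positive dimension. At the other extreme, Courte's construction realizes
every element of $\Wh(\pi_1 X)$ when $\dim X \geq 6$, and theorem \ref{main} turns into a
classification (corollary \ref{classification}).

For the factor $T^*S^1$, no Weinstein structure and no filling is needed, and there is no
restriction on the dimension.

\begin{thm}\label{circle}
\begin{enumerate}
\item If two Liouville manifolds $X$ and $X'$ are symplectomorphic, then $X \times T^*S^1$ and
$X' \times T^*S^1$ are Liouville deformation equivalent.
\item If two closed connected contact manifolds $(M, \ker\alpha)$ and $(M', \ker\alpha')$ have
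exact symplectomorphic symplectizations, then $(M \times T^*S^1, \ker(\alpha + p\,\d q))$ and
$(M' \times T^*S^1, \ker(\alpha' + p\,\d q))$ are contactomorphic.
\end{enumerate}
\end{thm}

Earlier results either assume more or conclude less. Courte's stabilization theorem \cite{Co2},
by connected sums, starts from a flexible $h$-cobordism. Eliashberg, N.~Ogawa and T.~Yoshiyasu
\cite{EOY} treat products with $\C$ up to symplectomorphism. M.~Hu and V.~Shende \cite{HS} deduce
from a symplectomorphism an equivalence of wrapped Fukaya categories. We do not settle the case
where $P$ is a point, which is the original problem (see section 5).

The idea of the proof is to regard $X$ and $X'$ as two Weinstein structures on one symplectic
manifold $V$. On $V \times P$, we use the first structure over some critical points of $P$ and
the second over the others. We interpolate in between, where the flow of $P$ has no zeros, and the
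result is again Weinstein. Two critical points of $P$ that are cancelled and created again can
change sides. In this way all of them can be made to change sides, at the cost of a few new
critical points of index $0$ and $1$, which account for the flexible cobordism.

This imitates the product formula for Whitehead torsion \cite{KS}. Letting a Liouville form depend
on a point of a base is the movie construction of \cite[\S 3.3]{El}. The closest precedent is
\cite[Proposition 2.42]{LST}, where O.~Lazarev, Z.~Sylvan and H.~L.~Tanaka turn a Liouville
homotopy between Weinstein structures on $X$ into a Weinstein structure on $X \times T^*[0,1]$. We
also use the Morse--Smale theory and the flexibility theorem of \cite{CE}, and E.~Murphy's loose
Legendrians \cite{Mu}.

Section 2 reviews Whitehead torsion. Section 3 sets up Weinstein structures and states the results
we take from \cite{CE}. The theorems are proved in section 4, and section 5 lists some open
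questions.

\section{Whitehead torsion}

A homotopy equivalence $u : K \to K'$ between compact connected manifolds, possibly with boundary,
has a torsion $\tau(u) \in \Wh(\pi_1 K)$ (see \cite{Coh}). It depends only on the homotopy class of
$u$, vanishes for diffeomorphisms, and is additive under composition. For a compact connected
manifold $Q$, the product formula \cite{KS} reads
\begin{equation}\label{product}
\tau(u \times \id_Q) = \chi(Q)\,\tau(u).
\end{equation}
Here $\Wh(\pi_1 K)$ is viewed as a subgroup of $\Wh(\pi_1 K \times \pi_1 Q)$, of which it is a direct
summand. The torsion of an $h$-cobordism is that of the inclusion of its lower boundary. By the
$s$-cobordism theorem, an $h$-cobordism of dimension $\geq 6$ is a product if and only if its torsion
vanishes, and every value occurs.

\begin{lem}\label{hcob}
Let $D'$ be a compact connected manifold of dimension $2d \geq 6$ with a Morse function whose critical
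points have index $\leq d$ and whose maximum is the regular level set $\partial D'$. Let $D$ be a lower
regular sublevel set such that $D \subset D'$ is a homotopy equivalence. Then
$W = D' \setminus \operatorname{int} D$ is an $h$-cobordism, and its torsion is that of $D \subset D'$.
\end{lem}

\begin{proof}
Turning the function upside down, $D'$ and $W$ are obtained from $\partial D'$, and $D$ from
$\partial D$, by attaching cells of dimension $\geq 3$. So all these spaces are connected and all
inclusions between them are isomorphisms on $\pi_1$. In the universal covers, the pairs
$(W, \partial D)$ and $(D', D)$ have the same based chain complex, which is acyclic. Thus
$\partial D \subset W$ is a homotopy equivalence with the stated torsion. By Poincar\'e duality,
$\partial D' \subset W$ is a homotopy equivalence too.
\end{proof}

\section{Weinstein structures and flexibility}

A \emph{Liouville form} is a $1$-form $\lambda$ such that $\d\lambda$ is symplectic. Its
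\emph{Liouville field} $Z$ is defined by $\iota_Z \d\lambda = \lambda$. A \emph{Liouville domain} is a
compact manifold with a Liouville form whose field points out of the boundary. A \emph{Weinstein}
domain or cobordism also carries a Morse function $\phi$, having the boundary components as regular
level sets, which is \emph{Lyapunov}:
\[Z\phi \geq \delta\,(|Z|^2 + |\d\phi|^2) \quad\text{for some } \delta > 0.\]
The stable manifolds of $Z$ are then isotropic, so the indices are at most half the dimension. A
\emph{Weinstein homotopy} is a smooth path of such structures in which births and deaths of critical
points are allowed, possibly several at the same time.

A \emph{Liouville manifold} is a manifold $X$ with a Liouville form whose field is complete, and with an
exhausting function $\phi$ such that $Z\phi \geq 0$ everywhere and $Z\phi > 0$ outside a compact set. It
is \emph{Weinstein} if $\phi$ is Morse and Lyapunov on compact sets. Changing $\phi$ at infinity, we can
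arrange that $Z\phi = 1$ outside a compact set. A \emph{domain of} $X$ is a sublevel set with $Z\phi>0$
outside its interior. The bounded orbits form the \emph{skeleton}, a compact set of volume zero. The
space of the other orbits is the \emph{contact manifold at infinity}. It is identified with any
transverse hypersurface meeting each of these orbits once. Products carry the sum of the forms and the sum
of the functions.

A Weinstein (or Liouville) \emph{deformation equivalence} from $X$ to $X'$ is a diffeomorphism between
domains under which the two structures are homotopic, as structures of Weinstein (or Liouville) domains.
By Gray's theorem, it induces a contactomorphism at infinity. Since $X$ retracts onto its domains, a
deformation equivalence determines a homotopy class of maps $X \to X'$, and any homotopy equivalence
$X \to X'$ has a well-defined torsion.

\begin{rem}\label{families}
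Suppose that $(\lambda_t, \phi_t)$ is a path on an open manifold and that the sets
$D_t = \{\phi_t \leq c\}$ form a compact family of Weinstein or Liouville domains, births and deaths being
allowed. Then $D_0$ and $D_1$ are deformation equivalent by a diffeomorphism isotopic to the inclusion.
Lyapunov functions for a given field form a convex cone, so the deformation class of a Weinstein manifold
does not depend on the choice of $\phi$. For the same reason, one factor of a product may be rescaled by a
positive constant.
\end{rem}

We need the following results from \cite[Proposition 12.12, Lemma 12.20, Propositions 12.21 and
12.22]{CE}. For (3), see also \cite[Theorem 4.1]{Mi}.

\begin{prop}[Cieliebak, Eliashberg]\label{moves}
Each of the following modifications is realized by a compactly supported Weinstein homotopy.
\begin{enumerate}
\item Near a non-degenerate critical point, the structure can be made isomorphic to any given local model
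of the same index, without creating critical points. The support can be arbitrarily small.
\item A pair of critical points of index $0$ and $1$ can be created in any given neighbourhood of a regular
point.
\item Two consecutive critical values can be exchanged, changing only the function, if no trajectory joins
the corresponding critical points.
\item In a cobordism with exactly two critical points, of consecutive indices and joined by a unique and
transverse trajectory, these points can be cancelled, relative to the boundary.
\end{enumerate}
\end{prop}

We use explicit local models. Let $Q$ be $\R^k$ or the circle, let $(q,p,w)$ be coordinates on
$T^*Q \times \C^l$, and let $\lambda_\C$ be the radial Liouville form of $\C^l$. For $g : Q \to \R$ with
$\|\Hess g\| \leq \frac12$, set
\[\beta_g = p\,\d q - \d\langle p, \nabla g\rangle + \lambda_\C, \qquad \varphi_g = g(q) + |p|^2 + |w|^2.\]
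The Liouville field is $(\nabla g,\ p - \Hess(g)p,\ w/2)$, and the derivative of $\varphi_g$ along it is at
least $|\nabla g|^2 + |p|^2 + |w|^2$. So $\varphi_g$ is Lyapunov, with the same critical points and indices
as $g$.

\begin{lem}\label{model}
Let $\rho$ be a compactly supported cutoff function of $|p|^2 + |w|^2$, equal to $1$ near $0$. Let $g_t$ be a
path of functions as above, with only birth-death singularities, such that the functions
$\gamma_t = g_t - g_0$ are supported in a compact set on which $|\nabla g_0| \leq 1$. If they are small
enough in the $C^1$ norm, depending on $\rho$, then
\[\bigl(\beta_{g_0} - \d(\rho\,\langle p, \nabla\gamma_t\rangle),\ \varphi_{g_0} + \rho\gamma_t\bigr)\]
is a compactly supported Weinstein homotopy whose critical points are those of $g_t$.
\end{lem}

\begin{proof}
Where $\rho$ is locally equal to $1$ or $0$, this is the model for $g_t$ or $g_0$. Elsewhere
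$|p|^2 + |w|^2$ is bounded below. There the $p$-component of the field is
$p - ((1-\rho)\Hess g_0 + \rho\Hess g_t)\,p$. Its other components, as well as the differential of the
function, differ from those for $g_0$ by $O(\|\gamma_t\|_{C^1})$. So the derivative of the function along
the field is at least $|p|^2 + |w|^2 - O(\|\gamma_t\|_{C^1}) > 0$.
\end{proof}

We equip $T^*S^1$ with the structure given by $g = \epsilon\cos q$, for a small $\epsilon>0$. It is Liouville
homotopic to the canonical one.

In a contact manifold of dimension $2n+1 \geq 5$, a \emph{loose chart} \cite{Mu} is a copy of
$B^3 \times \{|q'| \leq a,\ |p'| \leq a'\} \subset \R^3 \times T^*\R^{n-1}$, with contact form
$\alpha_{\mathrm{std}} + p'\d q'$ and with the Legendrian $(\text{zigzag}) \times \{p' = 0\}$. The product
$aa'$ is required to exceed a constant depending on the zigzag. A connected Legendrian is \emph{loose} if
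it meets some loose chart exactly in the Legendrian of that chart. A Weinstein cobordism of dimension $2d$
is \emph{flexible} if it can be cut along level sets into elementary cobordisms in which the attaching
spheres of the handles of index $d$ form loose links. This is automatic if there is no such handle.

\begin{thm}[Cieliebak, Eliashberg {\cite[Theorem 14.1 and Corollary 14.2]{CE}}]\label{flexible}
A flexible Weinstein structure on a product cobordism of dimension $\geq 6$ is homotopic, relative to the
lower boundary, to one without critical points.
\end{thm}

Finally, every symplectomorphism of Liouville manifolds is isotopic to an exact one \cite[Lemma 11.2]{CE}.
So our theorems concern two Liouville forms $\lambda_0$ and $\lambda_1 = \lambda_0 + \d f$ on one manifold
$V$.

\section{Main results}

\subsection{Interpolating between two Liouville forms}

Let $Z_0$ and $Z_1$ be the Liouville fields of $\lambda_0$ and $\lambda_1 = \lambda_0 + \d f$. We consider two
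situations.
\begin{itemize}
\item[(L)] Each $(V, \lambda_i, \phi_i)$ is a Liouville manifold, with $Z_i\phi_i = 1$ outside a compact set.
\item[(S)] Each $(V, \lambda_i)$ is the symplectization of a closed connected contact manifold, and
$\phi_i : V \to \R$ is a proper function with $Z_i\phi_i = 1$.
\end{itemize}
In case (S), the negative end is the one of finite volume, so it is the same for both forms. The linear
path from $\lambda_0$ to $\lambda_1$ gives no control at infinity. We replace it by a path built from
interlaced cutoffs, a standard device which also appears in \cite{HS}.

\begin{lem}\label{interpolation}
There are smooth families of functions $f_\sigma$ and $h_\sigma$ on $V$, for $\sigma \in [0,1]$, and a
constant $B$ with the following properties.
\begin{enumerate}
\item $f_0 = 0$ and $f_1 = f$.
\item For $i = 0,1$, $h_i = g_i \circ \phi_i$ with $g_i' > 0$, and $h_i$ is proper. In case \textup{(L)},
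$h_\sigma > 0$.
\item $|\partial_\sigma h_\sigma| \leq B$ and $|Z_\sigma h_\sigma| \leq B$, where $Z_\sigma$ is the Liouville
field of $\lambda_0 + \d f_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ run over the non-negative integers in case (L) and over all integers in case (S), and let
$i(k) \in \{0,1\}$ be the parity of $k$. Choose shells $S_k = \{a_k \leq \phi_{i(k)} \leq a_k + 1\}$ on which
$Z_{i(k)}\phi_{i(k)} = 1$, leaving every compact set, and such that
\[\{\phi_{i(k)} \leq a_k + 1\} \subset \{\phi_{i(k+1)} < a_{k+1}\}.\]
Let $\chi$ be a function equal to $0$ near the even shells and to $1$ near the odd ones. Let $u_1, u_2, u_3$
be smooth functions of $\sigma$ which go from $0$ to $1$ on the first, second and last third of $[0,1]$
respectively, and are constant elsewhere. Set
\[f_\sigma = u_1(\sigma)\chi f + u_3(\sigma)(1-\chi)f.\]
Then $Z_\sigma = Z_0$ on the even shells for $\sigma \leq \frac23$, and $Z_\sigma = Z_1$ on the odd shells for
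$\sigma \geq \frac13$.

Choose $g_0$ with $0 < g_0' \leq 2$, increasing by exactly $1$ on $[a_k, a_k+1]$ for each even $k$. On the rest
of the image of $\phi_0$, take $g_0'$ so small that its total integral there is at most $1$ and that
$|Z_\sigma(g_0\circ\phi_0)| \leq 2$ off the even shells for all $\sigma$. This is possible since $\phi_0$ is
proper. Then $h_0 = g_0\circ\phi_0$ satisfies $|Z_\sigma h_0| \leq 2$ on $V$ for $\sigma \leq \frac23$. In the
same way, the odd shells give $h_1$ with $|Z_\sigma h_1| \leq 2$ for $\sigma \geq \frac13$. From $S_k$ to
$S_{k+1}$, both functions equal $k/2$ up to an error bounded independently of $k$. So they are proper and
$h_1 - h_0$ is bounded. In case (L), we add constants to make them positive. The family
$h_\sigma = (1 - u_2(\sigma))h_0 + u_2(\sigma)h_1$ has the required properties.
\end{proof}

\subsection{Marked homotopies}

Let $(P, \beta, \varphi)$ be a Weinstein manifold of positive dimension. Consider a compactly supported
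Weinstein homotopy $(\beta_t, \varphi_t)$, and let $\cC \subset [0,1] \times P$ be its critical locus. A
\emph{marking} is a locally constant function $\cC \to \{0,1\}$. In other words, each critical point has a
mark which is constant in time, and two points which are born or die together have the same mark. Marked
homotopies can be reversed and concatenated.

We call \emph{hair} a Weinstein cobordism with exactly two critical points $o$ and $e$, of index $0$ and $1$,
such that exactly one of the two trajectories converging to $e$ comes from $o$. We also require the structure
near $o$ to be $(\lambda_\C, |w|^2 + \text{const})$.

\begin{prop}\label{marked}
Let $b$ be larger than all critical values of $\varphi$, and let $P_0 = \{\varphi \leq b\}$. There is a marked
homotopy which starts at $(\beta, \varphi)$ with all marks equal to $0$, and ends at a structure
$(\beta_1, \varphi_1)$ such that:
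\begin{enumerate}
\item $\{\varphi_1 \leq b\} = P_0$, the structure on $P_0$ is the original one, and all its critical points have
mark $1$;
\item for some $N$, the slabs $\{b + j - 1 \leq \varphi_1 \leq b + j\}$, $1 \leq j \leq N$, are hairs, and there
is no critical point above them.
\end{enumerate}
For $P = T^*S^1$, one can take $(\beta_1, \varphi_1) = (\beta, \varphi)$ and $N = 0$.
\end{prop}

\begin{proof}
On the circle, start from $\cos q$ and create a new maximum and a new minimum with mark $1$. Cancel the two old
critical points, then deform the function back to $\cos q$. Multiplying this path by $\epsilon$ and applying
lemma \ref{model} proves the last assertion.

In general, it suffices to apply the following claim to each critical point of $\varphi$ in turn, replacing $b$
by $b+1$ each time.

\smallskip
\noindent\emph{Claim. Let $y$ be a critical point of a marked Weinstein structure on $P$ whose critical values
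are less than $b$. There is a marked homotopy whose net effect is to change the mark of $y$ and to replace the
slab $\{b \leq \varphi \leq b+1\}$ by a hair, leaving everything else as it was.}
\smallskip

Let $m$ be the mark of $y$. We argue by induction on its index $k$.

Suppose $k = 0$. The points whose backward orbit converges to $y$ form an open set, the basin of $y$, and the
skeleton has volume zero. So the basin meets the interior of the slab. Choose a small open set $U$ with closure
in this intersection. Create in $U$ two critical points $o$ and $e$ of index $0$ and $1$, both with mark $m$, and
put the structure in normal form near $o$. The slab is a product cobordism, so exactly one of the two
trajectories converging to $e$ comes from $o$, and we have a hair. Followed backwards, the other trajectory
eventually leaves $U$ for good. From then on it is an orbit of the old field, so it converges to $y$.

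No other trajectory ends at $o$, $y$ or $e$. We can therefore lower these three points, in this order, below all
other critical points. Now $y$ and $e$ are consecutive and are joined by a unique trajectory, which is
transverse since $y$ has index $0$. Cancel them. Then run the cancellation backwards, giving mark $1-m$ to the
two points which are born, and undo the reordering. This proves the claim for $k = 0$.

Suppose $k \geq 1$. There is a path of functions $G_t$ on $\R^k$ with the following properties:
\begin{itemize}
\item $G_t = -|q|^2$ for $t = 0$, and outside a ball for all $t$;
\item the only accident is the birth of a maximum and of a point of index $k-1$;
\item $G_1$ is invariant under the reflection $r : q_1 \mapsto -q_1$, which exchanges its two maxima.
\end{itemize}
For $k = 1$ such a path $G^1_t$ is easy to draw. In general, write $q = (q_1, q')$ and take
$-|q|^2 + \mu(|q'|^2)(G^1_t(q_1) + q_1^2)$, where $\mu$ is a slowly varying cutoff function.

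Set $g_t(q) = \kappa\delta^2 G_t(q/\delta)$, with $\kappa>0$ so small that $\|\Hess g_t\| \leq \frac12$. The
function $g_0 = -\kappa|q|^2$ does not depend on $\delta$. By proposition \ref{moves}(1), we may deform the
structure near $y$ to the model given by $g_0$. For small $\delta$, lemma \ref{model} applies to both $g_t$ and
$g_t \circ r$. It gives two Weinstein homotopies, supported near $y$, with the same endpoints. At the end there
are two points $y'$ and $y''$ of index $k$ and one point $v$ of index $k-1$. Along the first homotopy, $y$ becomes
$y'$ and the pair $(v, y'')$ is born. Along the second, $y$ becomes $y''$ and the pair $(v, y')$ is born.

Follow the first homotopy, giving mark $1-m$ to $v$ and $y''$. By induction, change the mark of $v$ to $m$, which
produces the hair. Now $v$ and $y'$ both have mark $m$, so we can follow the second homotopy backwards. The point
$y''$ survives and returns to $y$ with mark $1-m$. It remains to undo the normal form.
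\end{proof}

\subsection{Twisted products}

We combine lemma \ref{interpolation}, in case (L), with the marked homotopy of proposition \ref{marked}. Let
$Y_t$ be the Liouville field of $\beta_t$. Choose a smooth compactly supported family $s_t : P \to [0,1]$ which
equals the marking near $\cC$, with $s_0 = 0$ everywhere and $s_1 = 1$ near $P_0$. For positive constants $A$ and
$C$, define on $V \times P$
\begin{equation}\label{twisted}
\Lambda_t = \lambda_0 + C\beta_t + \d\bigl(f_{s_t(y)}(x)\bigr), \qquad
\Phi_t(x,y) = h_{s_t(y)}(x) + A\varphi_t(y).
\end{equation}
The form $\d\Lambda_t = \d\lambda_0 + C\d\beta_t$ is symplectic, and the functions $\Phi_t$ are exhausting,
uniformly in $t$. Define $S_t$ by $\iota_{S_t}\d\beta_t = \d s_t$. Omitting $t$, and writing a dot for
$\partial_\sigma$, the Liouville field of $\Lambda$ is
\begin{equation}\label{field}
\cZ = Z_{s(y)} + Y + C^{-1}\dot f_{s(y)}(x)\,S.
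\end{equation}
Since the derivative of $s$ along $S$ is zero, we get
\begin{equation}\label{derivative}
\cZ\Phi = Z_s h_s + \dot h_s\,(Ys) + A\,(Y\varphi) + AC^{-1}\dot f_s\,(S\varphi).
\end{equation}

\begin{prop}\label{twistedprop}
Choose $A$, then $c$, then $C$ large enough, and set $D_t = \{\Phi_t \leq c\}$ and $D = \{\Phi_1 \leq Ab\}$.
\begin{enumerate}
\item The $(D_t, \Lambda_t)$ form a family of Liouville domains. On $D_t$ we have $\cZ_t\Phi_t \geq 0$, with
equality exactly at the points $(x,y)$ where $y$ is a critical point of $\varphi_t$, with some mark $i$, and
$Z_i\phi_i(x) = 0$.
\item If $(\lambda_0, \phi_0)$ and $(\lambda_1, \phi_1)$ are Weinstein, then $(D_t, \Lambda_t, \Phi_t)$ is a Weinstein
homotopy. At a critical point $(x,y)$, the index is the sum of those of $x$ and $y$.
\item $D_0$ is a domain of $(V, \lambda_0) \times (P, C\beta)$, and $D \subset D_1$ is a domain of
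$(V, \lambda_1) \times (P, C\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T \subset [0,1] \times P$ be the closure of $\{0 < s < 1\}$. It is compact and disjoint from $\cC$, so
$Y\varphi$ has a positive lower bound on it. Take $A$ such that
\begin{equation}\label{choiceA}
A\,(Y\varphi) \geq 2 + B + B|Ys| \quad \text{on } T.
\end{equation}
Let $H$ be an upper bound for $h_0$ and $h_1$ on the compact sets $\{Z_0\phi_0 = 0\}$ and $\{Z_1\phi_1 = 0\}$. We also
require $H/A$ to be smaller than all non-zero differences among the numbers $b + j$, $0 \leq j \leq N$, and the
critical values of $\varphi_1$. Next take $c$ larger than $A(b+N)$ and than $H + A\max_{\cC}\varphi_t$. The union of
the $D_t$ is compact and does not depend on $C$. So we can take $C$ such that the last term of \eqref{derivative} has
absolute value at most $1$ on it.

Over $T$, lemma \ref{interpolation}(3) and \eqref{choiceA} give $\cZ\Phi \geq 1$ on $D_t$. Off $T$, the function $s$ is
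locally equal to some $i \in \{0,1\}$, and $(\Lambda_t, \Phi_t)$ is locally the product
$(\lambda_i + C\beta_t,\ h_i + A\varphi_t)$. This identifies the zeros of $\cZ\Phi$, and they lie below the level $c$.
Assertions (1) and (2) follow.

Since $s_0 = 0$, the assertion about $D_0$ is clear. Since $h_\sigma > 0$, the set $D$ lies in $V \times P_0$, where
$s_1 = 1$ and the structure of $P$ is the original one. Hence $D = \{h_1 + A\varphi \leq Ab\}$. By the choice of $A$, its
interior contains all zeros of $Z_1h_1 + A\,Y_0\varphi$.
\end{proof}

\subsection{Flexibility}

Suppose now that $\lambda_0$ and $\lambda_1$ are Weinstein and that $\dim V = 2n \geq 4$. Consider the Weinstein cobordism
\[W = \{Ab \leq \Phi_1 \leq c\}.\]
Its critical points lie over the hairs, so they have index at most $n+1$. If $\dim P \geq 4$, then $W$ has no handle of
middle index and is flexible. When $P$ is a surface, we have to find loose charts.

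Let $(V, \lambda)$ be a Liouville manifold and let $N_\lambda$ be the contact manifold at infinity of $V \times \C$. Fix a
round disc $\Delta \subset \C$ centred at $0$. Let $\theta$ be the periodic coordinate on $\partial\Delta$ such that
$\lambda_\C = \d\theta$ and $\theta = 0$ on the positive real axis. Then $V \times \partial\Delta$, with the contact form
$\lambda + \d\theta$, is an open subset of $N_\lambda$.

\begin{rem}\label{shift}
If $G : V \to \R$ has compact support, the map $(x, \theta) \mapsto (x, \theta - G(x))$ extends to a contactomorphism
$N_\lambda \to N_{\lambda + \d G}$. To see this, represent both manifolds by the rounded boundary of the product of $\Delta$
with a large domain of $V$, and extend by the identity.
\end{rem}

A Legendrian which crosses the belt sphere of a subcritical handle exactly once is known to be loose (see \cite{CM}). The
next lemma is a variant in which only part of the belt sphere is available.

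\begin{lem}\label{loose}
Let $\Sigma \subset V$ be a compact set, invariant under the Liouville flow, which coincides near one of its points with a
Lagrangian submanifold $L$. Then there is a loose chart in $N_\lambda$ whose Legendrian is contained in
$L \times \{\theta = 0\}$ and is the whole intersection of the chart with $\Sigma \times \{\theta = 0\}$.
\end{lem}

\begin{proof}
The Liouville field is tangent to $L$, so $\lambda$ vanishes on $L$. In Darboux coordinates with $L = \{p = 0\}$, we have
$\lambda = p\,\d q + \d G$ with $G = 0$ on $L$. Cut $G$ off, subtract its differential from $\lambda$, and apply remark
\ref{shift}. This does not move $\Sigma \times \{\theta = 0\}$, and $\Sigma$ remains invariant. So we may assume that
$\lambda = p\,\d q$ on an open box $O$, symmetric in $p$, with $\Sigma \cap O = \{p = 0\}$. The box is invariant under the
backward flow.

The skeleton of $V$ has volume zero, so it misses two points $(q_0, \pm p_0)$ of $O$. After an affine change of the
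coordinate $q$, we may assume that $q_0 = 0$ and $p_0 = (1, 0, \dots, 0)$. Write $q = (q_1, q')$ and $p = (p_1, p')$. For
small $\delta$, the set $\{|q_1|, |q'|, |p'| \leq \delta,\ |p_1| \leq 1\}$ lies in $O$, and its two faces $\{p_1 = \pm 1\}$ miss
the skeleton. For $\epsilon > 0$, consider the hypersurface
\[E = \bigl\{p_1^2 + |w|^2/\epsilon = 1,\ \ |q_1|, |q'|, |p'| \leq \delta\bigr\} \subset O \times \C.\]
It is transverse to the Liouville field $p\,\partial_p + \frac12 w\,\partial_w$. It meets each orbit at most once, because $O$
is invariant under the backward flow. It misses the skeleton of $V \times \C$, because $p_1 = \pm1$ when $w = 0$. So $E$ embeds
in $N_\lambda$. The orbits through $\Sigma \times \{\theta = 0\}$ fill $\Sigma \times \R_{>0}$, and they meet $E$ exactly in
$\{p = 0,\ w = \sqrt\epsilon\}$.

Substitute $q_1 = \epsilon\tilde q_1$, $w = \sqrt\epsilon\,\tilde w$ and $p' = \epsilon\tilde p'$. Then $E$ becomes
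\[\bigl(\{|\tilde q_1| \leq \delta/\epsilon\} \times S^2\bigr) \times \bigl\{|q'| \leq \delta,\ |\tilde p'| \leq \delta/\epsilon\bigr\},\]
with contact form $\epsilon(\alpha + \tilde p'\d q')$. Here $\alpha = p_1\d\tilde q_1 + \lambda_\C$ is a form on $\R \times S^2$
which does not depend on $\epsilon$. The Legendrian becomes $\ell \times \{\tilde p' = 0\}$, where
$\ell = \{p_1 = 0,\ \tilde w = 1\}$.

The pair $(\R \times S^2, \ell)$ is the universal cover of the standard contact $S^1 \times S^2$ with the Legendrian knot
$S^1 \times \{\mathrm{pt}\}$. This knot is Legendrian isotopic to its own double stabilization (Gompf's move 6 in \cite{Go}, see
also \cite{DG}). So there is a Darboux ball in $\R \times S^2$ which meets $\ell$ in a zigzag. On this ball
$\alpha = e^u\alpha_{\mathrm{std}}$, with $u$ bounded and independent of $\epsilon$. Taking $e^{-u}\tilde p'$ as a new coordinate,
we find in $E$ the product of this ball with $\{|q'| \leq \delta,\ |p'| \leq \delta e^{-\max u}/\epsilon\}$. For small $\epsilon$,
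this is a loose chart.
\end{proof}

\begin{prop}\label{Wflexible}
If $A$ and then $C$ are large enough, $W$ is flexible.
\end{prop}

\begin{proof}
We may assume that $P$ is a surface, and that each of $\phi_0$ and $\phi_1$ has distinct critical values. By the choice of $A$, the
critical values of $\Phi_1$ on $W$ are then distinct, and they are ordered first according to $\varphi_1$. We cut $W$ into cobordisms
with one critical point each. A critical point of index $n+1$ is of the form $(x,e)$, where $(o,e)$ is a hair, $e$ has some mark $j$,
and $x$ is a critical point of $\phi_j$ of index $n$. We must show that its attaching sphere is loose.

Let $i$ be the mark of $o$. Let $\Delta$ be the component of $\{\varphi_1 \leq \varphi_1(o) + \eta\}$ containing $o$, with $\eta$ so small
that $\Delta$ is a round disc in the radial model and $s_1 = i$ near $\Delta$. We take $A > H/\eta$. Then the part $N$ of the level set
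$\{\Phi_1 = A(\varphi_1(o) + \eta)\}$ lying in $V \times \Delta$ is the boundary of a domain of $(V, \lambda_i) \times \C$. Thus
$N = N_{\lambda_i}$.

Let $K \subset V$ be the union of the stable manifolds of $x$ and of the lower critical points of $\phi_j$. It is compact and invariant
under $Z_j$. Near $x$ it coincides with the stable manifold of $x$, which is Lagrangian. The critical points of $\Phi_1$ between $N$ and
$(x,e)$, the latter included, are those in $K \times \{e\}$. We now determine where their stable manifolds meet $N$.

Take points $y_+$ and $y_-$ very close to $e$ on the two trajectories converging to $e$, with $y_+$ on the one coming from $o$. Near
$V \times \{e\}$ the flow is a product. So the stable manifolds in question consist of $K \times \{e\}$ and of the orbits through
$K \times \{y_\pm\}$. As $C \to \infty$, the field \eqref{field} converges on compact sets, with all derivatives, to $Z_{s(y)} + Y$. The flow
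of this limit covers the flow of $Y$. It is complete, since by lemma \ref{interpolation}(3) the function $h_{s(y)}(x)$ has bounded derivative
along it.

The backward $Y$-orbit of $y_-$ gets below the level $\varphi_1(o)$ without meeting $\Delta$. For large $C$, the projections to $P$ of the
backward orbits of $K \times \{y_-\}$ do the same. By \eqref{choiceA} and the choice of $C$, the function $\varphi_1$ is non-decreasing along
$\cZ$ in $D_1$. Hence these orbits never meet $N$.

Let $U \subset V$ be a compact neighbourhood of $K$. The backward flow of the limit field takes $U \times \{y_+\}$ diffeomorphically onto a
subset of $V \times \{\theta_0\}$, for some $\theta_0 \in \partial\Delta$, and we may assume $\theta_0 = 0$. So for large $C$, the backward flow of
$\cZ$ takes $U \times \{y_+\}$ onto a piece of the graph $\{\theta = G\} \subset V \times \partial\Delta$ of a compactly supported function $G$.
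This holonomy preserves the kernel of $\Lambda_1$, and therefore matches the characteristic foliations of the two hypersurfaces. These are
directed by the Liouville fields of $\lambda_j$ and of $\lambda_i + \d G$. So the image of $K \times \{y_+\}$ is the graph of $G$ over a compact set
$\Sigma \subset V$ which is invariant under the Liouville flow of $\lambda_i + \d G$. Near the image of $x$, this set is a Lagrangian $L$.

By remark \ref{shift}, the pair formed by $N$ and its intersection with our stable manifolds is contactomorphic to
$(N_{\lambda_i + \d G},\ \Sigma \times \{\theta = 0\})$. Apply lemma \ref{loose}. The resulting chart meets the stable manifold of $(x,e)$ exactly in
its Legendrian, and it misses the stable manifolds of the intermediate critical points. The flow therefore carries it to the level just below
$(x,e)$, where it is a loose chart for the attaching sphere.
\end{proof}

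\subsection{The $s$-cobordism theorem}

\begin{proof}[Proof of theorem \ref{main}]
We may assume that $\psi$ is exact. Let $V = X$, let $\lambda_1$ be the Liouville form of $X$, and let $\lambda_0$ be the pull-back by $\psi$ of that of
$X'$. By proposition \ref{twistedprop} and remark \ref{families}, $D$ is deformation equivalent to a domain of $X \times P$, and $D_1 = D \cup W$ is
deformation equivalent to $D_0$, hence to a domain of $X' \times P$. All the diffeomorphisms between subsets of $V \times P$ used here are isotopic to the
inclusions. So the inclusion $D \subset D_1$ corresponds to the homotopy class of $\psi \times \id_P$. It is thus a homotopy equivalence, with torsion
$\chi(P)\tau(\psi)$ by \eqref{product}. By lemma \ref{hcob}, $W$ is an $h$-cobordism with this torsion. It is flexible by proposition \ref{Wflexible}. This
proves (1).

If $\chi(P)\tau(\psi) = 0$, then $W$ is a product by the $s$-cobordism theorem. By theorem \ref{flexible}, a Weinstein homotopy removes all its critical
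points. Then $D$ and $D_1$ are deformation equivalent by a diffeomorphism isotopic to the inclusion. Conversely, a deformation equivalence is a
diffeomorphism between compact domains, so its torsion vanishes. This proves (2).
\end{proof}

Fix $X$ and $P$. Say that two symplectomorphisms $\psi_1 : X \to X_1$ and $\psi_2 : X \to X_2$ onto Weinstein manifolds are \emph{$P$-equivalent} if
$(\psi_2\psi_1^{-1}) \times \id_P$ is homotopic to a Weinstein deformation equivalence.

\begin{cor}\label{classification}
If $\dim X \geq 6$, $\dim P > 0$ and $\chi(P) = \pm 1$, then Whitehead torsion is a bijection from the set of $P$-equivalence classes onto $\Wh(\pi_1 X)$.
\end{cor}

\begin{proof}
By theorem \ref{main}(2) and additivity, the map is well defined and injective. Every element of $\Wh(\pi_1 X)$ is the torsion of an $h$-cobordism starting
from the boundary of a domain of $X$. By \cite[Corollary 4.5 and Remark 4.6]{Co1}, attaching this cobordism with a flexible structure gives a Weinstein
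manifold symplectomorphic to $X$, by a map homotopic to the inclusion of the domain.
\end{proof}

\subsection{Liouville manifolds and symplectizations}

\begin{proof}[Proof of theorem \ref{circle}]
We take $P = T^*S^1$ with the marked homotopy of proposition \ref{marked}, which has no hair.

For (1), apply proposition \ref{twistedprop}. Now $\cZ_1\Phi_1 > 0$ on $D_1 \setminus \operatorname{int} D$, so the Liouville flow shrinks $D_1$ onto $D$. Hence
$D_0$ and $D$ are Liouville deformation equivalent.

For (2), we are in case (S), with $(V, \lambda_0)$ and $(V, \lambda_1)$ the symplectizations of $M$ and $M'$. Define $\Lambda_t$ and $\Phi_t$ by \eqref{twisted},
choosing $s_1$ to be a function of $\varphi$. Let $N_t = \{\Phi_t = 0\}$. The part of $N_t$ over a compact subset of $P$ is compact. Outside a fixed compact subset
of $P$, neither $N_t$ nor $\Lambda_t$ depends on $t$. Choose $A$ as in \eqref{choiceA}, and then $C$ such that the last term of \eqref{derivative} has absolute value
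at most $1$ on all the $N_t$. Since $Z_ih_i > 0$ everywhere, we get $\cZ_t\Phi_t > 0$ along $N_t$. So the $N_t$ form a compactly supported family of contact manifolds,
and $N_0$ is contactomorphic to $N_1$ by Gray's theorem.

The flow of $\Lambda_0 = \lambda_0 + C\beta$ is complete, and $\Phi_0$ increases from $-\infty$ to $+\infty$ along each orbit. So $N_0$ is the space of orbits. The same
holds for $\{\phi_0 = 0\} \times P$, so $N_0$ is contactomorphic to $(M \times P, \ker(\alpha + C\beta))$ for a suitable contact form $\alpha$. We have
$\beta = p\,\d q + \d G$ for a function $G$ on $P$. Flowing in $M$ along the Reeb field for time $CG(y)$ removes the exact term. Rescaling $p$ by a function on $M$ then
removes $C$ and the dependence on the choice of $\alpha$. So $N_0$ is $M \times T^*S^1$.

For $t = 1$, we have $S\varphi = 0$ because $s_1$ is a function of $\varphi$. Thus $\cZ_1\varphi = Y\varphi$, the last term of \eqref{derivative} vanishes, and
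$\cZ_1\Phi_1 > 0$ on all of $V \times P$. The field $\cZ_1$ is complete, since $Y\varphi$ grows at most linearly with $\varphi$ and $h_{s(y)}(x)$ has bounded derivative
along $\cZ_1$. In the past, each orbit enters $V \times P_0$ and stays there. In the future, it either stays there or ends up in the region $\{s_1 = 0\}$. So $\Phi_1$
increases from $-\infty$ to $+\infty$ along each orbit, and $N_1$ is the space of orbits of $\cZ_1$.

On $V \times P_0$, the form $\Lambda_1$ equals $\lambda_1 + C\beta$. The identity of $V \times P_0$ therefore extends to a diffeomorphism of $V \times P$ which conjugates the
two Liouville flows, and hence identifies the two forms. So $N_1$ is the space of orbits of $\lambda_1 + C\beta$, which is $M' \times T^*S^1$ by the previous argument.
\end{proof}

\section{Questions}

\begin{enumerate}
\item Does theorem \ref{main} hold when $P$ is a point? In particular, does the symplectic form of a simply connected Weinstein manifold determine its contact manifold at
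infinity? By theorem \ref{main}, a counterexample cannot be detected by any invariant of $X$ which can be recovered from the Weinstein deformation class of $X \times P$ for
some $P$ of positive dimension.
\item Are two closed contact three-manifolds with symplectomorphic symplectizations contactomorphic? This question from \cite{Co1} has been answered positively by N.~Iida
when both structures are overtwisted, and for several classes of three-manifolds \cite{Ii1, Ii2}. By theorem \ref{circle}, any counterexample with exact symplectomorphic
symplectizations disappears after multiplication by $T^*S^1$.
\item Is there a parametric version of corollary \ref{classification}? One may expect that, stably, the finite type Weinstein structures on a fixed symplectic manifold $X$ form a
space with the homotopy type of the stable $h$-cobordism space of $X$.
\end{enumerate}

\end{document}
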